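# Dynamic weighted matching in general graphs: ratio 2+ε in constant time, and a low-loss reduction for every ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a $(2+\varepsilon)$-approximate maximum weight matching of a fully dynamic general graph in expected amortized time $\tilde O(\varepsilon^{-5})$ per update. The previous bound for this ratio was polylogarithmic in $n$ and exponential in $1/\varepsilon$. We also show that any dynamic algorithm for unweighted bipartite matching, with any constant approximation ratio, gives one for weighted general matching. The ratio changes by a factor $1-\varepsilon$, and the update time by a factor depending only on $\varepsilon$. For amortized update time, this answers a question left open by Bernstein and Chen (SODA 2026).

## 1. Introduction

An initially empty simple graph $G=(V,E)$ on $n$ vertices undergoes edge insertions and deletions. We must explicitly maintain a heavy matching. Let $m$ and $\Delta$ be upper bounds on the number of edges and the degree.

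As in [BCD+25, BC26, Che26a], weights are integers in $[1,W]$ with $W=n^{O(1)}$, and we use a word RAM with $\Theta(\log n)$-bit words. Initialization on the empty graph is not counted. We take $n^{-O(1)}\le\varepsilon\le1$. The notation $\tilde O$ hides only powers of $\log(2/\varepsilon)$.

Write $\mu_w(G)$ for the maximum weight of a matching and $\nu(G)$ for the maximum size. A matching is *$\alpha$-approximate* if it weighs at least $\alpha\mu_w(G)$. A *$c$-MWM* is a $(1/c)$-approximate matching.

### Previous results

The following are the known bounds for general weighted graphs with at most polylogarithmic update time.

| Source | Ratio $c$ | Update time |
|---|---|---|
| Anand, Baswana, Gupta, Sen [ABGS12] | 8, or 4.9108 in expectation | $O(\log n\log W)$ |
| Solomon [Sol16] | 8 | $O(\log W)$ |
| Stubbs, Vassilevska Williams [SW17], with [Sol16] | $4+\varepsilon$ | $O(\varepsilon^{-2}\log^2W)$ |
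| Bernstein, Dudeja, Langley [BDL21], with [Sol16] | $3+\varepsilon$ (bipartite: $2+\varepsilon$) | $\varepsilon^{-O(1/\varepsilon)}\log W$ |
| [BDL21] | $2+\varepsilon$ | $\operatorname{polylog}n$, exponential in $1/\varepsilon$ |
| **Theorem 1** | $2+\varepsilon$ | $\tilde O(\varepsilon^{-5})$ |

The last bound of [BDL21] is worst-case and holds against an adaptive adversary. The others are expected amortized bounds against an oblivious adversary.

Smaller ratios are much more expensive. For example, ratio $3/2+\varepsilon$ takes roughly $m^{1/4}$ time [BDL21], and ratio $1+\varepsilon$ takes $\tilde O(\sqrt m\,\varepsilon^{-3})$ time [GP13, BCD+25, Che26a]. Even without weights, no algorithm is known that maintains a matching of constant ratio below 2 in polylogarithmic time.

A parallel line of work converts an $\alpha$-approximate unweighted algorithm into a weighted one.

- The reduction of [SW17] gives $(1/2-\varepsilon)\alpha$.
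- The reduction of [BDL21] gives $(1-\varepsilon)\alpha$ in bipartite graphs, but only $(2/3-\varepsilon)\alpha$ in general graphs. Its overhead is $\varepsilon^{-O(1/\varepsilon)}\log W$.
- Bernstein et al. [BCD+25] call the removal of this loss "probably the main open problem in the area", even with overhead exponential in $1/\varepsilon$.
- Bernstein and Chen [BC26], and then Chen [Che26b], remove the loss when the given algorithm is itself nearly exact. Their overhead is polynomial in $1/\varepsilon$. The case of arbitrary $\alpha$ is explicitly left open in [BC26].

### New results

**Theorem 1.** There is a randomized fully dynamic algorithm that maintains a $(2+\varepsilon)$-MWM of a general graph in expected amortized time $\tilde O(\varepsilon^{-5})$ against an oblivious adversary. The approximation guarantee holds after every update with probability 1.

This removes the dependence on $n$ and $W$, and makes the dependence on $1/\varepsilon$ polynomial. In particular, ratio $2+1/\operatorname{polylog}n$ is achievable in polylogarithmic time.

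**Theorem 2.** Let $0<\alpha\le1$. Suppose a fully dynamic algorithm $\mathcal A$ explicitly maintains an $\alpha$-approximate matching in unweighted bipartite graphs, in amortized time $U(n,m,\Delta)\ge1$. Then a $(1-\varepsilon)\alpha$-approximate matching can be maintained in weighted general graphs in amortized time
$$\alpha^{-2}\,\Gamma\cdot U(\Gamma n,\Gamma m,\Delta),\qquad \Gamma=\min\{2^{O(1/\varepsilon)},\,(2W/\varepsilon)^{O(1)}\}.$$
The reduction is deterministic. It preserves the adversary model of $\mathcal A$, whether oblivious or adaptive.

As examples, we apply Theorem 2 to two unweighted algorithms. The first is the deterministic $(1/2-\varepsilon)$-approximation of [BHN16], with amortized time $\operatorname{poly}(\log n,1/\varepsilon)$. The second is that of Behnezhad and Khanna [BK22, Theorem 1.1], which achieves the bounds in items 2–4 below on unweighted bipartite graphs.

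**Corollary 3.** For fixed $\varepsilon,\delta>0$, the following approximations can be maintained in weighted general graphs, in the stated amortized times.

1. $1/2-\varepsilon$, deterministically, in time $\operatorname{polylog}n$.
2. $1/2+\Omega_\delta(1)$ in time $\Delta^\delta\operatorname{polylog}n$.
3. $0.563-\varepsilon$ in time $\min\{\Delta^{1/4},m^{1/8}\}\operatorname{polylog}n$.
4. $0.612-\varepsilon$ in time $\min\{\Delta^{1/3},m^{1/6}\}\operatorname{polylog}n$.

Items 2–4 are randomized, against an oblivious adversary.

Items 3 and 4 also improve the constants $0.532$ and $0.609$ that [BK22] obtains for *unweighted* general graphs.

### Ideas and credit

Theorem 1 maintains a local-ratio certificate of the kind that Paz and Schwartzman use in streaming [PS17]; see also [GW19]. The ordering condition in this certificate survives the removal of any of its entries. We can therefore repair the certificate by random sampling and eviction. The levels and the charging argument adapt ideas from dynamic maximal matching [BGS11, Sol16, AS21].

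Theorem 2 uses graph unfolding [KLST01, BDL21], together with lazy rebuilding and shifted weight windows [GP13]. The new step enforces the odd-set constraints by penalizing a sparse set of edges. It works for any $\alpha$, and it needs only edge updates to $\mathcal A$. Its analysis uses online gradient descent [Zin03] and the standard fact that only small odd sets matter. Lagrangian treatments of odd sets appear earlier in [AG14].

## 2. Tools

We use four known results.

**(T1)** [DP14] A $(1-\varepsilon)$-approximate matching of a weighted graph with $m$ edges can be computed deterministically in time $\tilde O(m/\varepsilon)$.

**(T2)** [Che26a, improving BCD+25] In a fully dynamic general graph with maximum degree $\Delta$ and polynomially bounded weights, a $(1-\varepsilon)$-approximate matching can be maintained explicitly and deterministically in amortized time $\tilde O(\Delta\varepsilon^{-3})$.

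**(T3)** (Egerváry) Let $F$ be a bipartite graph with nonnegative integer weights $c$. There are integers $\pi_v\ge0$ with $\pi_u+\pi_v\ge c(uv)$ on every edge and $\sum_v\pi_v=\mu_c(F)$.

**(T4)** (Edmonds) Call $x\in\mathbb R_{\ge0}^E$ a *fractional matching* if $\sum_{e\ni v}x(e)\le1$ for all $v$. Such an $x$ is a convex combination of matchings if and only if $x(E[Q])\le(|Q|-1)/2$ for every odd set $Q\subseteq V$.

For any fractional matching $x$, the vector $\frac23x$ satisfies the condition in (T4). Hence
$$w\cdot x\le\tfrac32\,\mu_w(\operatorname{supp}x).\tag{1}$$

The *scale* of an edge is $s(e)=\lfloor\log_2w(e)\rfloor$. A graph is *$d$-sparse* if every vertex has at most $d$ incident edges of each scale. Both of our algorithms maintain a sparse subgraph and then apply the following lemma.

**Lemma 4.** If a dynamic graph $H$ is always $d$-sparse, then a $(1-\varepsilon)$-approximate matching of $H$ can be maintained deterministically in amortized time $\tilde O(d\log(2d)\,\varepsilon^{-3})$ per update of $H$.

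*Proof.* First we bound $w(H)$. Build a matching greedily in order of decreasing weight. Charge each edge to a chosen edge that shares an endpoint with it and is at least as heavy, possibly itself. At one endpoint of a chosen edge $e$, the charges of scale $s(e)$ total at most $d\,w(e)$. Those of lower scales total at most $d\,2^{s(e)+1}\le2d\,w(e)$. Thus $w(H)\le6d\,\mu_w(H)$.

Let $k=\lceil\log_2(24d/\varepsilon)\rceil$. At each vertex, list the incident edges by nonincreasing scale and mark the first $(k+1)d$. Let $H'$ consist of the edges marked at both ends.

Let $h_v$ be the largest weight at $v$, or $0$ if $v$ is isolated. An edge that is unmarked at $v$ lies at least $k+1$ scales below the top scale at $v$, so it weighs at most $2^{-k}h_v$. Restricting an optimal matching of $H$ to $H'$ therefore loses at most
$$2^{-k}\sum_vh_v\le2^{1-k}w(H)\le\tfrac\varepsilon2\mu_w(H).$$
Run (T2) on $H'$ with accuracy $\varepsilon/2$ and degree bound $(k+1)d$.

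Each list can be updated in $O(1)$ time. It suffices to keep a bit mask of the nonempty scales, a pointer to the first edge of each scale, and a pointer to the last marked edge. An update of $H$ changes $O(1)$ marks, and so causes $O(1)$ updates of $H'$. We perform the deletions first. ∎

## 3. Proof of Theorem 1

### 3.1 The algorithm

Let $K$ be the power of two in $[12/\varepsilon,24/\varepsilon)$, and set
$$\eta=1/K,\qquad b=4K\log_2K,\qquad B=16b.$$

The *class* of an edge $e=uv$ is $c=\lfloor\log_Kw(e)\rfloor$. The edge *uses* four *slots*: $(u,c)$, $(u,c+1)$, $(v,c)$ and $(v,c+1)$. Two edges are *near* if they use a common slot. Equivalently, they share a vertex and their classes differ by at most 1. Every edge is near itself.

The algorithm places *tokens* on current edges. An edge may carry several tokens. A token $\tau$ has a *value* $\delta(\tau)>0$ and an integer *level* $\ell(\tau)\ge0$, both fixed at creation. It inherits the weight $w(\tau)$, scale, slots and nearness relation of its edge. A token is *live* until it is removed.

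Let $\operatorname{load}_\ell(e)$ be the total value of the live tokens near $e$ that have level at least $\ell$. The *height* of $e$ is the largest $\ell\ge0$ such that
$$\operatorname{load}_\ell(e)\ge(1-\eta)w(e).$$
If there is no such $\ell$, the height is $-1$. The algorithm stores the height of every edge. It uses two procedures.

**Create$(X,\ell)$.** The precondition is that $X$ is a set of at least $B^\ell$ edges, all using a common slot and all of height less than $\ell$.

1. Choose $e\in X$ uniformly at random.
2. *Evict* (remove) every token near $e$ of level less than $\ell$.
3. Put on $e$ a new token of level $\ell$ and value $w(e)-\operatorname{load}_\ell(e)$.
4. Call Repair$(R,\ell)$, where $R$ consists of the slots of $e$ and of the evicted tokens.

**Repair$(R,\ell)$.**

1. For each $\sigma\in R$, collect the set $X_\sigma$ of edges that use $\sigma$ and have stored height at most $\ell$.
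2. Recompute the heights of all collected edges.
3. Let $X$ be a largest set $X_\sigma$. If $|X|\ge B^{\ell+1}$, call Create$(X,\lfloor\log_B|X|\rfloor)$.

Updates are handled as follows.

- To insert $e$, compute and store its height.
- To delete $e$, remove it and all its tokens. If it had tokens, call Repair$(R,\ell)$, where $R$ is the set of slots of $e$ and $\ell$ is the largest level removed.
- In both cases, finish by calling Create$(\{f\},0)$ for an edge $f$ of height $-1$, as long as such an edge exists.

Let $H$ be the graph of edges that carry tokens. The output is the matching that Lemma 4 maintains on $H$, with accuracy $\eta$. Termination is proved in Lemma 7.

### 3.2 Invariants and approximation

**Lemma 5.**

(a) After step 2 of Repair, all stored heights are correct. Every call to Create meets its precondition.

(b) Every live token $\tau$ has $\delta(\tau)>\eta\,w(\tau)$. The total value of $\tau$ and the older live tokens near it is at most $w(\tau)$.

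(c) Each vertex is incident to at most $2K$ live tokens of each scale. Each slot is used by at most $b$ live tokens, so each edge is near at most $4b$ live tokens.

*Proof.* (a) We use induction over the execution. Consider a call Repair$(R,\ell)$. All tokens added or removed since the heights were last correct have level at most $\ell$, and all their slots lie in $R$. Edges that use no slot of $R$ are thus unaffected.

Also, $\operatorname{load}_j$ is unchanged for every $j>\ell$. So heights above $\ell$ are unchanged, and heights at most $\ell$ remain at most $\ell$. It follows that step 2 corrects every height. A call made in step 3 has level at least $\ell+1$, so its precondition holds. The precondition of Create$(\{f\},0)$ is immediate.

(b) The precondition gives $\operatorname{load}_\ell(e)<(1-\eta)w(e)$, so the new value exceeds $\eta\,w(e)$. After the evictions, every token near $e$ has level at least $\ell$. The total value near $e$, including the new token, is then exactly $w(e)$. From then on, the set of older live tokens only shrinks.

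(c) Since $K$ is a power of two, edges of the same scale have the same class. So the tokens of scale $s$ at a vertex are pairwise near. Applying (b) to the youngest shows that their total value is below $2^{s+1}$. Each has value above $\eta2^s$, so there are at most $2K$ of them. Finally, a slot serves two classes, which comprise $2\log_2K$ scales. ∎

In particular, $H$ is always $2K$-sparse.

**Lemma 6.** After every update, $\mu_w(H)\ge\frac{1-3\eta}2\,\mu_w(G)$.

*Proof.* Let $D$ be the total value of the live tokens, and let $M^*$ be an optimal matching of $G$. No edge has height $-1$, and each token is near at most two edges of $M^*$. Hence
$$(1-\eta)\mu_w(G)\le\sum_{e\in M^*}\operatorname{load}_0(e)\le2D.$$

Scan the live tokens from youngest to oldest. Select a token if it is not near one already selected. Let $I$ be the set of edges of the selected tokens. Every unselected token is near a younger selected token, so Lemma 5(b) gives $D\le w(I)$.

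If two edges of $I$ share a vertex, their classes differ by at least 2, so their weights differ by a factor greater than $K$. Choose a matching in $I$ greedily by decreasing weight. At each endpoint, a chosen edge $e$ excludes weight at most
$$w(e)(K^{-1}+K^{-2}+\cdots)=\frac{w(e)}{K-1}.$$
The matching therefore weighs at least $\frac{K-1}{K+1}w(I)\ge(1-2\eta)D$. ∎

The output thus weighs at least $\frac{1-4\eta}2\mu_w(G)$. Since $\eta\le\varepsilon/12$ and $\varepsilon\le1$, this is at least $\mu_w(G)/(2+\varepsilon)$.

### 3.3 Running time

Fix a sequence of $t$ updates. Treat each insertion as creating a new edge, so there are at most $t$ edges in all. Define the *mass* of a token $\tau$ to be $B^{\ell(\tau)}$. Let $\Phi$ be the total mass of all tokens ever created.

**Lemma 7.** The algorithm always terminates, and $\mathbb E[\Phi]\le32bt$.

*Proof.* Creating a token of level $\ell$ evicts at most $4b$ tokens, each of mass at most $B^{\ell-1}$. Their total mass is at most $B^\ell/4$. So after any number of creations,
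$$\text{total evicted mass}\le\tfrac14\cdot\text{total created mass}.\tag{2}$$

The tokens of one edge that have not been evicted are all live simultaneously, either now or just before that edge was deleted. There are thus at most $b$ of them. Every token has mass at most $|X|\le t$. By (2), the created mass never exceeds $\frac43bt^2$. Each creation adds at least 1 to it, so the algorithm terminates and $\Phi$ is bounded.

Order all edges by deletion time. Put the edges that are never deleted last, in a fixed order. Because the adversary is oblivious, this order does not depend on the algorithm's random choices.

Suppose a token $\tau$ is created from the set $X$. Let $Y(\tau)\subseteq X$ consist of the chosen edge and the edges of $X$ that precede it in the order. Call $\tau$ *good* if $|Y(\tau)|\ge|X|/2$. Conditioned on the history before the random choice, $X$ and $\ell$ are fixed, and $\tau$ is good with probability at least $1/2$. Summing over the boundedly many calls gives
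$$\mathbb E[\text{mass of good tokens}]\ge\tfrac12\mathbb E[\Phi].\tag{3}$$

Suppose that $\tau$ is never evicted and that $f\in Y(\tau)$. The edge $f$ was present when $\tau$ was created, and the edge of $\tau$ is not deleted before $f$. So $\tau$ is live just before $f$ is deleted, or at the end of the sequence if $f$ is never deleted. Moreover, $\tau$ is near $f$, because all edges of $X$ share a slot.

By Lemma 5(c), each edge $f$ therefore lies in $Y(\tau)$ for at most $4b$ never-evicted tokens $\tau$. A good token has mass at most $2|Y(\tau)|$. Hence the good, never-evicted tokens have total mass at most $8bt$. Combining this with (2) and (3) gives
$$\tfrac12\mathbb E[\Phi]\le\tfrac14\mathbb E[\Phi]+8bt.\qquad∎$$

It remains to bound the work in terms of $\Phi$. Each slot stores its tokens in a list sorted by level. It stores its edges in doubly linked lists, one for each height. A global list holds the edges of height $-1$.

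The height of an edge can be computed in $O(b)$ time by merging four token lists, counting each token once. Steps 1–3 of Create take $O(b+|X|)$ time, and every call has $|X|<B^{\ell+1}$.

In Repair we have $|R|=O(b)$. Excluding its final call, Repair$(R,\ell)$ therefore takes time $O(b(\ell+1)+b^2|X|)$. We charge this time as follows.

- If $|X|<B^{\ell+1}$, charge the level-$\ell$ token whose creation or deletion caused the call.
- Otherwise, charge the token created in step 3. Its level $\ell'>\ell$ satisfies $|X|<B^{\ell'+1}$.

Each token $\tau$ is charged at most three times, and each charge is $O(b^2B^{\ell(\tau)+1})$. Maintaining the tokens thus takes $O(bt+b^3\Phi)$ time.

The graph $H$ undergoes at most $2\Phi$ updates. By Lemma 4, each costs $\tilde O(K^4)$ amortized time. By Lemma 7, the expected total time is $\tilde O(K^5t)=\tilde O(\varepsilon^{-5}t)$. This proves Theorem 1. ∎

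## 4. Proof of Theorem 2

In this section, set
$$K=\lceil18/\varepsilon\rceil,\qquad\eta=1/K,\qquad T=K^4.$$

### 4.1 From fractional to integral matchings by edge penalties

A bipartite algorithm naturally supplies fractional matchings of $G$. Rounding a single one can lose a factor $3/2$. The next lemma shows that a short sequence of them avoids this loss. Products such as $wq$ are coordinatewise.

**Lemma 8.** Let $0<\beta\le1$ and $q_1=0\in[0,1]^E$. For $j=1,\dots,T$, do the following.

- Let $x_j$ be any fractional matching with
$$(w(1-q_j))\cdot x_j\ge\beta\,\mu_{w(1-q_j)}(G).$$
- Let $y_j$ be the indicator vector of any matching in $\operatorname{supp}q_j$ with
$$(wq_j)\cdot y_j\ge\beta\,\mu_{wq_j}(G).$$
- Let $q_{j+1}$ be $q_j+\eta(x_j-y_j)$, with each coordinate clipped to $[0,1]$.

Then $S=\bigcup_j\operatorname{supp}x_j$ satisfies $\mu_w(S)\ge\beta\mu_w(G)/(1+3\eta)$.

*Proof.* Let $P=\mu_w(S)$ and $g_j=x_j-y_j$. Let $\bar x$ and $\bar y$ be the averages of the $x_j$ and the $y_j$. Every $q_j$, and hence every $y_j$, is supported on $S$. So $w\cdot\bar y\le P$, and (1) gives $w\cdot\bar x\le\frac32P$.

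We have $\mu_w(G)\le\mu_{w(1-q_j)}(G)+\mu_{wq_j}(G)$. Adding the two hypotheses therefore gives
$$\beta\mu_w(G)\le w\cdot x_j-\sum_ew(e)\,q_j(e)\,g_j(e).\tag{4}$$

Fix an edge, and omit it from the notation. Set $a=1$ if $\bar x>\bar y+\eta^2$, and $a=0$ otherwise. Clipping does not increase the distance to $a$, so
$$(q_{j+1}-a)^2\le(q_j-a)^2+2\eta g_j(q_j-a)+\eta^2g_j^2.$$
Sum over $j$, use $q_1=0$ and $g_j^2\le x_j+y_j$, and divide by $2\eta T$. This yields
$$-\frac1T\sum_jq_jg_j\le-a(\bar x-\bar y)+\frac{a\eta^3}2+\frac\eta2(\bar x+\bar y).\tag{5}$$

By the choice of $a$, we have $a\eta^2\le\bar x$. Define $z=\bar x-a(\bar x-\bar y)$ on each edge. For either value of $a$,
$$0\le z\le\bar x\qquad\text{and}\qquad z\le\bar y+\eta^2.$$
Averaging (4) over $j$ and substituting (5) gives
$$\beta\mu_w(G)\le w\cdot z+\eta\,w\cdot\bar x+\tfrac\eta2\,w\cdot\bar y\le w\cdot z+2\eta P.\tag{6}$$

Since $z\le\bar x$, the vector $z$ is a fractional matching supported on $S$. Let $Q$ be a vertex set of odd size $k$. If $k\le K$, then $z\le\bar y+\eta^2$ gives
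$$z(E[Q])\le\frac{k-1}2+\eta^2\binom k2\le(1+\eta)\frac{k-1}2.$$
If $k\ge K+1$, the degree constraints give
$$z(E[Q])\le\frac k2\le(1+\eta)\frac{k-1}2.$$
By (T4), $z/(1+\eta)$ is a convex combination of matchings of $S$. So $w\cdot z\le(1+\eta)P$, and (6) finishes the proof. ∎

### 4.2 Fractional matchings from an unweighted bipartite algorithm

We apply the unfolding of [KLST01, BDL21] to the bipartite double cover. Given weights $c:E\to\{0,\dots,C\}$, define an unweighted bipartite graph $G^c$ as follows.

- It has vertices $v_i$ and $v'_i$ for all $v\in V$ and $1\le i\le C$.
- Each ordered pair $(u,v)$ with $uv\in E$ generates the edges $u_iv'_{c(uv)+1-i}$ for $1\le i\le c(uv)$.

This graph has $2Cn$ vertices, at most $2Cm$ edges, and degree at most $\Delta$. The endpoints of a maximum matching cover the edges of $G$, so $\nu(G^c)\le4C\nu(G)$.

**Lemma 9.** Given an $\alpha$-approximate matching $N$ of $G^c$, we can compute in time $(|N|+1)K^{O(1)}$ a fractional matching $x\in\{0,\frac12,1\}^E$ with
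$$c\cdot x\ge(1-\eta)\alpha\,\mu_c(G)\qquad\text{and}\qquad|\operatorname{supp}x|\le3\nu(G).$$

*Proof.* The edges generated by a matching of $G$ form a matching of $G^c$. Hence $|N|\ge2\alpha\mu_c(G)$.

Let $F$ be the bipartite graph on $V\cup V'$ that has an edge $uv'$ of weight $c(uv)$ whenever $N$ contains an edge generated by $(u,v)$. Take $\pi$ from (T3) for $F$.

Every edge $u_iv'_k\in N$ has $i+k=c(uv)+1\le\pi_u+\pi_{v'}+1$. By integrality, $i\le\pi_u$ or $k\le\pi_{v'}$. So the vertices $u_i$ with $i\le\pi_u$ and $v'_k$ with $k\le\pi_{v'}$ cover $N$. There are at most $\mu_c(F)$ such vertices, and therefore $\mu_c(F)\ge|N|$.

Use (T1) to compute a $(1-\eta)$-approximate matching of $F$. Let $x(uv)$ be half the number of its edges among $uv'$ and $vu'$. Then $x$ is a fractional matching, and $c\cdot x\ge(1-\eta)|N|/2$. Applying (1) with unit weights gives $|\operatorname{supp}x|\le2\sum_ex(e)\le3\nu(G)$. ∎

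### 4.3 Small weights

**Lemma 10.** For integer weights in $[1,W]$, a $(1-7\eta)\alpha$-approximate matching can be maintained in amortized time
$$\alpha^{-2}(KW)^{O(1)}\,U(4KWn,4KWm,\Delta).$$
The reduction is deterministic and preserves the adversary model.

*Proof.* Let $C=2KW$. We store penalty vectors $q_1,\dots,q_T\in[0,1]^E$, each as a separate list of its nonzero entries. All entries will be multiples of $1/(2K)$. Hence
$$c_j=2Kw(1-q_j)$$
takes values in $\{0,\dots,C\}$. An independent copy $\mathcal A_j$ of $\mathcal A$ runs on $G^{c_j}$.

Each update of $G$ is passed at once to every copy, as at most $2C$ edge updates. An inserted edge gets penalty 0 in every $q_j$. A deleted edge is dropped from the penalty lists and from the output matching $M$.

*Rebuilding.* A rebuild runs the process of Lemma 8 afresh from $q_1=0$, with $\beta=(1-\eta)\alpha$. Round $j$ has three steps.

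1. Replace the stored $q_j$ by the newly computed one. For each edge whose penalty changes, delete the edges it generated in $\mathcal A_j$ and then insert the new ones.
2. Read the matching of $\mathcal A_j$ and obtain $x_j$ by Lemma 9.
3. Obtain $y_j$ by running (T1) with accuracy $\eta$ on $\operatorname{supp}q_j$, with weights $wq_j$. Compute $q_{j+1}$.

Since $x_j$ is half-integral, the penalties remain multiples of $1/(2K)$. After round $T$, use (T1) to replace $M$ by a $(1-\eta)$-approximate matching of $S$. Then set
$$r=\left\lfloor\frac{\eta\alpha\,(w\cdot x_1)}{2W}\right\rfloor.$$
The next rebuild takes place at the end of the $(r+1)$-st following update. On the initial empty graph, $r=0$.

*Approximation.* Let $\mu$ be the value of $\mu_w(G)$ at a rebuild. By Lemma 9 and (1), we have $\alpha\mu/2\le w\cdot x_1\le3\mu/2$. Therefore
$$rW\le\eta\alpha\mu\qquad\text{and}\qquad r+1\ge\max\Big\{1,\frac{\eta\alpha^2\mu}{4W}\Big\}.\tag{7}$$
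By Lemma 8, the rebuilt matching satisfies
$$w(M)\ge\frac{(1-\eta)^2}{1+3\eta}\,\alpha\mu\ge(1-5\eta)\alpha\mu.$$
During the next $r$ updates, $w(M)$ stays at least $(1-6\eta)\alpha\mu$, and the optimum stays at most $(1+\eta)\mu$. So $M$ is always $(1-7\eta)\alpha$-approximate.

*Time.* At the next rebuild,
$$\nu(G)\le\mu_w(G)\le\mu+(r+1)W\le2\mu+W.$$
By Lemma 9, the old and new penalty vectors each have $O(T(\mu+W))$ nonzero entries. The rebuild therefore makes $O(T^2C(\mu+W))$ updates to the copies of $\mathcal A$ in total. Each matching that it reads has $O(C(\mu+W))$ edges, so its remaining work is $(KW)^{O(1)}(\mu+W)$. Charging all of this to the preceding $r+1$ updates, and using (7), gives the stated bound.

*Adversaries.* The reduction makes no random choices of its own. If $\mathcal A$ works against an adaptive adversary, then each copy works however its input is generated.

Suppose instead that $\mathcal A$ needs an oblivious adversary, and fix the update sequence of $G$. Since $q_1=0$ always, the input of $\mathcal A_1$ is fixed. The rebuild times depend only on the updates and the outputs of $\mathcal A_1$. Every rebuild restarts from $q_1=0$. So the entire input of $\mathcal A_j$ is determined by the updates and the random bits of $\mathcal A_1,\dots,\mathcal A_{j-1}$.

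That input is thus independent of the random bits of $\mathcal A_j$. Conditioned on it, the guarantees of $\mathcal A$ apply to $\mathcal A_j$. Expected time bounds carry over by linearity. High-probability guarantees carry over by a union bound, for fixed $\varepsilon$ and polynomially long sequences. ∎

Lemma 10 proves Theorem 2 with $\Gamma=(2W/\varepsilon)^{O(1)}$.

### 4.4 Removing the dependence on $W$

We use a variant of the shifting argument of [GP13]. It subtracts a small amount from each weight instead of discarding weight classes. This narrows the windows from $\varepsilon^{-O(1/\varepsilon)}$ to $2^{O(1/\varepsilon)}$.

For each integer $i$, possibly negative, define
$$w_i(e)=\lfloor w(e)/2^i\rfloor-4.$$
Let $G_i$ consist of the edges with $i\le s(e)<i+K$ and $w_i(e)>0$, weighted by $w_i$. These weights are integers in $[1,2^K]$. Each edge lies in at most $K$ of the graphs $G_i$.

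**Lemma 11.** Let $M_i$ be a $\gamma$-approximate matching of $G_i$ for every $i$. Then $H=\bigcup_iM_i$, with the original weights, is $K$-sparse and satisfies
$$\mu_w(H)\ge(1-10\eta)\gamma\,\mu_w(G).$$

*Proof.* Edges of a given scale come from at most $K$ matchings, so $H$ is $K$-sparse.

Fix a residue $\rho$ modulo $K$. Scan the matchings $M_i$ with $i\equiv\rho$ in decreasing order of $i$. Keep each edge that is disjoint from the edges already kept.

A kept edge $e\in M_i$ excludes at most two edges of each $M_{i-jK}$ with $j\ge1$. Each of those edges weighs less than $2^{i-(j-1)K}$. So $e$ excludes total weight at most $4\cdot2^i$. Since
$$w(e)\ge2^iw_i(e)+4\cdot2^i,$$
the weight of $e$ pays for its own term $2^iw_i(e)$ and for the full weight of every edge it excludes. Hence
$$\mu_w(H)\ge\sum_{i\equiv\rho}2^iw_i(M_i).$$

Now average over $\rho$. Let $M^*$ be an optimal matching of $G$. We have $w_i(M_i)\ge\gamma\,w_i(M^*\cap G_i)$ and $2^iw_i(e)\ge w(e)-5\cdot2^i$. Including the terms with $w_i(e)\le0$ can only decrease the sum. Therefore
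$$\mu_w(H)\ge\frac\gamma K\sum_{e\in M^*}\ \sum_{i=s(e)-K+1}^{s(e)}\big(w(e)-5\cdot2^i\big)\ge\frac\gamma K\sum_{e\in M^*}(K-10)\,w(e).\qquad∎$$

We now finish the proof of Theorem 2. We may assume $2^K\le n$, since otherwise running (T1) after every update takes only $2^{O(1/\varepsilon)}$ time.

Run Lemma 10 independently on each $G_i$, with weight bound $2^K$. Maintain the union $H$ of the resulting matchings, with multiplicities. When a matching is replaced, remove its old edges before adding the new ones, so that $H$ stays $K$-sparse. Apply Lemma 4 to $H$ with accuracy $\eta$. The approximation factor is at least
$$(1-\eta)(1-10\eta)(1-7\eta)\alpha\ge(1-18\eta)\alpha\ge(1-\varepsilon)\alpha.$$

Each update of $G$ affects at most $K$ graphs $G_i$, and their inputs depend only on the updates of $G$. The number of changes to $H$ is at most the time spent in Lemma 10. Lemma 4 spends $K^{O(1)}$ amortized time per change. The total amortized time is therefore
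$$\alpha^{-2}\,2^{O(K)}\,U\big(2^{O(K)}n,\,2^{O(K)}m,\,\Delta\big).$$
This proves Theorem 2. ∎

## 5. Open questions

All our time bounds are amortized, and we have not proved worst-case versions. We do not know whether ratio exactly 2 can be maintained for weighted graphs in polylogarithmic time. It is also open whether Theorem 2 holds with $\Gamma=\operatorname{poly}(1/\varepsilon)$ for every $\alpha$. By [BCD+25], combining arbitrary $\alpha$-approximate matchings of weight intervals cannot achieve this.
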